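# A power saving for translation-invariant quadratic forms in dense sets

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $Q(x)=x^TQx$, where $Q$ is a symmetric integer $s\times s$ matrix. We assume that $Q$ is indefinite and *translation invariant*, meaning $Q\mathbf 1=0$. The constant vectors are the *trivial* zeros. For disjoint $X,Y\subset[s]$, let $r(X,Y)$ be the rank of the submatrix $Q_{X,Y}$. The *off-rank* of $Q$ is $r=\max r(X,Y)$.

**Previous results.** Suppose $A\subset[N]$ contains only trivial zeros.

- Keil [K1] proved $|A|\ll N(\log\log N)^{-c}$ for $s\ge17$, and more precisely when $r\ge5$ or $s\ge5+3r$. In [K2] he obtained $N(\log N)^{-c}$ for $r\ge5$. Zhao [Z2] reduced the number of variables to nine.
- For subsets of the primes, relative density bounds $(\log\log N)^{-c}$ are due to Zhao [Z3] for $s\ge10$ under a rank condition, and to Pei, Tan, Zhang and Zhao [PTZZ] for generic forms with $s=8$.
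- One can apply Szemerédi's theorem to a fixed nontrivial zero. Then [LSS] gives $|A|\ll N\exp(-(\log\log N)^{c})$, and the bounds announced in [O2] give $|A|\ll N\exp(-(\log N)^{c})$.

Power savings have recently been obtained for square differences [O1] and for similar copies of a simplex in $\mathbb Z^d$ [LMP]. I know of no general power saving for Keil's problem. This paper proves one.

Put $\chi(X,Y)=1$ if $Q$ has rank at least $2$ on $\{u\in\mathbb Q^X:u^TQ_{X,Y}=0\}$, and $\chi(X,Y)=0$ otherwise. Call $Q$ *generic* if it has rank $s-1$ and, for all disjoint nonempty $X,Y$,
$$r(X,Y)=\min(|X|,|Y|),\qquad \chi(X,Y)=1\ \text{ whenever }|X|\ge|Y|+2 .$$
Each of these conditions holds on a nonempty Zariski-open set of translation-invariant forms. Indeed, the off-diagonal entries are free parameters. For the last condition, arrange $\mathbf 1^TQ_{X,Y}\neq0$ and add a large multiple of $\sum_{i,i'\in X}(x_i-x_{i'})^2$.

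**Theorem 1.** *Suppose that one of the following holds:*

- *(a) $r\ge5$, or $r\ge3$ and $\operatorname{rank}Q\ge16$;*
- *(b) $s\ge8$ and $Q$ is generic;*
- *(c) $\operatorname{rank}Q=s-1\ge110$.*

*Then there is $c=c(Q)>0$ such that every $A\subset[N]$ containing no zero of $Q$ with pairwise distinct coordinates satisfies*
$$|A|\ll_Q N^{1-c}.$$

**Corollary 2.** *For every indefinite translation-invariant $Q$ of rank at least $110$, a set $A\subset[N]$ with only trivial zeros satisfies $|A|\ll_QN^{1-c(Q)}$.*

*Proof.* Take a nonsingular principal submatrix of size $\operatorname{rank}Q$, and set all the other variables equal to one another. The resulting form has the same rank and signature, and satisfies (c). ∎

Theorem 1 applies directly to sets of primes of relative density $N^{-c/2}$. It does not cover all forms in Keil's theorem. In particular, forms with $r\le2$ and rank below $110$ are not treated. Two of its features are unavoidable.

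*Some rank hypothesis is needed.* The form $(x_1+\dots+x_{s-1}-(s-1)x_s)^2-2(x_1-x_2)^2$ satisfies Keil's hypotheses for $s\ge17$. Behrend's construction [B] gives sets of size $N^{1-o(1)}$ with only trivial zeros.

*The exponent must depend on $Q$, even for fixed $s$ and rank $s-1$.* Take
$$Q=b^2\sum_{i\le s-2}(x_i-2x_{i+1}+x_{i+2})^2-(x_1-x_2)^2.$$
Let $A$ consist of the integers whose base-$b$ digits lie in $3B$, where $B\subset[0,b/3)$ is a Behrend set. A nontrivial zero has $x_1\ne x_2$. The highest digit at which $x_1,x_2,x_3\in A$ disagree then shows that $|x_1-2x_2+x_3|>|x_1-x_2|/b$, which is impossible. Such sets have size $N^{1-o_{b\to\infty}(1)}$.

**Method and credit.** We pass to an extremal progression, as in the inductions on scale in [LMP] and [O1]. Density would be an adequate measure of size if the local factors of the equation were $1+O(p^{-1-c})$ as multilinear forms. This holds in case (a), but for off-rank one the error can have size $p^{-1/2}$ however many variables there are. We therefore measure a set by a reflection-positive norm of its rational Fourier lift, an idea I take from [O1].

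The main new ingredient is Proposition 6. It constructs signed weights on the quadric that are within $p^{-1-c}$ of a reflection-positive kernel. The bilinear estimates develop ideas of [L, K1, Z1], and geometric means over cuts also appear in [LMP]. No theorem from [O1], [O2] or [LMP] is used.

**Notation.** Implied constants may depend on $Q$ and $\varepsilon$. The letters $c,C$ denote positive constants depending only on $Q$. Finite sets carry the uniform probability measure. We write $c_q$ for the Ramanujan sum, $\tau$ for the divisor function, and
$$H_q(x)=c_q(Q(x)),\qquad \lambda(X,Y)=\tfrac12\big(r(X,Y)+\chi(X,Y)+\chi(Y,X)-2\big).$$
Thus $\sum_{l\le i}H_{p^l}=p^i1_{p^i\mid Q}$.

## 2. Bilinear estimates

In all cases $\operatorname{rank}Q\ge5$. We use the following standard consequences of the Gauss sum and divisor bounds (see [D]).

- **(F1)** $\mathbb E H_q\ll q^{-3/2}$, and the singular series is positive.
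- **(F2)** For $t$ uniform in $[0,1]^s$, the variable $Q(t)$ has a bounded continuous density, which is positive at $0$.
- **(F3)** There are $O(M^{s-3+\varepsilon})$ zeros in $[M]^s$ with two equal coordinates, since $Q$ has rank at least $3$ on every hyperplane.
- **(F4)** Fix any variables, leaving free a set on which $Q$ has rank at least $3$. Then the means of $p^i1_{p^i\mid Q}$ and $|H_{p^i}|$ are $O(1)$.

**Lemma 3.** *The following hold for any integral quadratic form. Write $\lambda=\lambda(X,Y)$.*

*(i) For any values of the variables outside $X\cup Y$, the kernel $H_q$ has norm $\ll\tau(q)q^{-\lambda}$ on $L^2((\mathbb Z/q)^X)\times L^2((\mathbb Z/q)^Y)$.*

*(ii) If $X\cup Y=[s]$, $U\ge2$ and $|\phi|\le1$, then $\int_{U\le|\beta|\le2U}\phi(\beta)e(\beta Q(t))\,d\beta$ has norm $\ll U^{-\lambda}\log U$ on $L^2([0,1]^X)\times L^2([0,1]^Y)$.*

*(iii) Suppose some partition $[s]=X\sqcup Y$ satisfies*
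$$r(X,Y)\ge1,\qquad r(X,Y)+2\chi(X,Y)+2\chi(Y,X)\ge5. \tag{1}$$
*Let $\mathfrak m$ be the complement of the arcs $|\alpha-a/q|\le R/M^2$ with $q\le R$. Then for $|f_i|\le1$,*
$$\int_{\mathfrak m}\Big|\mathbb E_{x\in[M]^s}\,e(\alpha Q(x))\prod_if_i(x_i)\Big|\,d\alpha\ll M^{-2+\varepsilon}R^{-1/2}.$$

*Proof.* Write $Q=Q_1(x)+2x^TQ_{X,Y}y+Q_2(y)$ and $\rho=r(X,Y)$. If $\chi(X,Y)=1$, choose integer vectors $u_1,u_2$ with $u_i^TQ_{X,Y}=0$ that span a nondegenerate plane. Otherwise take $u_1=u_2=0$. With $u=n_1u_1+n_2u_2$, put
$$F_\alpha(x)=\mathbb E_{n_1,n_2}F(x+u)\,e(\alpha Q_1(x+u)).$$
The $n_i$ range over $\mathbb Z/q$, $[0,1]$ and $[M]$ in the three parts respectively, and functions are extended by zero. Define $G_\alpha$ likewise. The form with kernel $e(\alpha Q)$ at $(F,G)$ equals the form with kernel $e(2\alpha x^TQ_{X,Y}y)$ at $(F_\alpha,G_\alpha)$.

(i) For $(a,q)=1$, the latter kernel at $\alpha=a/q$ has norm $\ll q^{-\rho/2}$ by orthogonality. Also
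$$\sum_{a\bmod q}\|F_{a/q}\|_2^2\le\|F\|_2^2\,\max_{x,h}\,q\,\mathbb P_u\big(Q_1(x+u)\equiv h\big).$$
The maximum is at most $q$. If $\chi(X,Y)=1$, the bound for binary Gauss sums makes it $\ll\sum_a(a,q)/q\le\tau(q)$. Apply Cauchy–Schwarz in $a$.

(ii) By Plancherel, the kernel has norm $\ll U^{-\rho/2}$ on bounded boxes. Using a Fejér majorant,
$$\int_{|\beta|\le2U}\|F_\beta\|_2^2\,d\beta\ll\|F\|_2^2\,\sup_{x,h}\,U\,\mathbb P_u\big(|Q_1(x+u)-h|\le1/U\big).$$
The supremum is at most $U$, and is $O(\log U)$ if $\chi(X,Y)=1$. Conclude as before.

(iii) Let $M'=CM$. Write $\alpha=a/q+\beta$ with $q\le M'$ and $|\beta|\le1/(qM')$, and put $\Xi(\alpha)=(q+qM^2|\beta|)^{-1/2}$. Then $\Xi\le R^{-1/2}$ on $\mathfrak m$, and $\int_0^1\Xi^4\ll M^{-2+\varepsilon}$. By [K1, Lemma A.1],
$$\sum_{|h|\le M'}\min(M',\|\alpha h\|^{-1})\ll M^{2+\varepsilon}\,\Xi^2.$$
Schur's test applied to $TT^*$ now bounds the normalised norm of the kernel by $M^\varepsilon\Xi^\rho$. So the integrand is $\ll M^\varepsilon\Xi^\rho\|F_\alpha\|_2\|G_\alpha\|_2$.

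Both norms are $O(1)$. If $\chi(X,Y)=1$, then $\int_0^1\|F_\alpha\|_2^2\ll M^{-2+\varepsilon}$, because $Q_1(x+u)=Q_1(x+u')$ has $O(M^{2+\varepsilon})$ solutions for each $x$. The same holds for $G$. Extract one factor $\sup_{\mathfrak m}\Xi$. By (1), two factors remain among $\Xi^2,\Xi^2,\|F_\alpha\|_2,\|G_\alpha\|_2$ with mean square $O(M^{-2+\varepsilon})$. Apply Cauchy–Schwarz. ∎

**Lemma 4.** *If the columns of $Q$ indexed by $U$ are independent, then $Q$ has rank at least $|U|-2r$ on*
$$\mathcal K=\{u\in\mathbb Q^U:(Qu)_i=0\text{ for all }i\notin U\}.$$

*Proof.* The space $\mathcal K$ has codimension at most $r$ in $\mathbb Q^U$. The map $u\mapsto Qu$ embeds its radical in its annihilator, which has dimension at most $r$. ∎

In particular, if $\operatorname{rank}Q=s-1$, then $\chi(X,Y)=1$ for every proper subset $X$ with $|X|\ge2r+2$.

In case (a) some partition has $\lambda\ge3/2$. This is clear for $r\ge5$. For $r=4$, let $X$ be the rows of a nonsingular off-diagonal minor of order $4$, and apply Lemma 4 inside $Y$. For $r=3$, separate the rows and columns of such a minor of order $3$, placing eight independent columns of $Q$ on each side.

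It follows that (1) holds in case (a). In case (b) it holds with $|X|=3$. In case (c) we may assume $r\le2$, and then any partition with $r(X,Y)\ge1$ and $|X|,|Y|\ge6$ will do.

## 3. Kernels on a cube

Let $V=\mathbb F_2^k$, with basis $e_1,\dots,e_k$, and let $d=2^k$. A *kernel* on a finite set $\Omega$ is a function $T$ on $\Omega^V$. It defines the multilinear form
$$T(f_v)=\mathbb E_x\,T(x)\prod_{v\in V}f_v(x_v).$$
We write $T(f)$ when all $f_v=f$. A direction $j$ splits $V$ into two halves, which we identify by $v\mapsto v+e_j$. This turns $T$ into a bilinear form $T_j(F,G)$ on functions of half of the variables.

A real kernel $\nu$ is *reflection positive* if every $\nu_j$ is symmetric and positive semidefinite. Tensor products preserve this property. Put $\|f\|_\nu=\nu(f)^{1/d}$ for real $f$. Cauchy–Schwarz in each direction in turn gives the chessboard estimate (compare [FILS]):
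$$|\nu(f_v)|\le\prod_v\|f_v\|_\nu. \tag{2}$$
Expanding $\nu(f+g)$ then shows that $\|\cdot\|_\nu$ is a seminorm.

Let $\|T\|_j$ be the infimum of those $t$ for which there are probability measures $\alpha,\beta$ with
$$|T_j(F,G)|\le t\,\|F\|_{L^2(\alpha)}\|G\|_{L^2(\beta)}\quad\text{for all }F,G.$$
For real $T$, let $\|T\|_{j,j'}$ be the infimum of $(\|B\|_{j'}\|B'\|_{j'})^{1/2}$ over real kernels $B,B'$ such that $B_j,B'_j$ are symmetric positive semidefinite and
$$T_j(F,G)^2\le B_j(F,F)\,B'_j(G,G).$$
Taking $B,B'$ diagonal gives the middle inequality in
$$|\mathbb ET|\le\|T\|_{j,j'}\le\|T\|_j\le\mathbb E|T|,$$
and the other two are immediate.

Both norms are subadditive, by Cauchy–Schwarz. Both are submultiplicative under tensor products, because bounds for bilinear forms with respect to Hilbert seminorms tensorise. Neither changes when a kernel modulo $q$ is viewed modulo a multiple of $q$.

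**Lemma 5.** *If $T$ is a real kernel on $\Omega$ and $\nu$ is reflection positive on $\Omega'$, then for $f_v:\Omega\times\Omega'\to\mathbb R$,*
$$|(T\otimes\nu)(f_v)|\le\|T\|_{j,j'}\max_{v\in V,\ a\in\Omega}\|f_v(a,\cdot)\|_\nu^d.$$

*Proof.* Normalise the maximum to be $1$. Let $F,G$ be the products of the $f_v$ over the two halves. Regard them as functions of the $\Omega$-variables with values in the space with inner product $\nu_j$. By (2), all their values have norm at most $1$. This gives the bound $\|T\|_j$.

For $B,B'$ as above, tensorisation gives
$$(T\otimes\nu)_j(F,G)^2\le(B\otimes\nu)_j(F,F)\,(B'\otimes\nu)_j(G,G).$$
Apply the first bound to each factor, in direction $j'$. ∎

## 4. The local construction

Choose a list $X_1,\dots,X_k$ of subsets of $[s]$, with complements $Y_j$. Define $v_i\in V$ by $v_i(j)=1_{i\in X_j}$. In all our lists the $v_i$ will be distinct.

For $b\in V$, *block $b$* is $(b+v_1,\dots,b+v_s)$, and $b+v_i$ has *role $i$* in it. Direction $j$ splits the roles of every block into $X_j$ and $Y_j$. If no four distinct $v_i$ sum to zero, then distinct blocks share at most two vertices. A function of $s$ variables is regarded as a kernel through block $0$.

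Given a nonempty set $J$ of pairs of directions, put
$$\|T\|_*=\prod_{(j,j')\in J}\|T\|_{j,j'}^{1/|J|}.$$
This is submultiplicative, and it can replace $\|T\|_{j,j'}$ in Lemma 5. Fix $m=20$, and let $\mathcal H_p=\sum_{i=0}^IH_{p^i}$ with $I\ge m$. All estimates below are uniform in $I$.

**Proposition 6.** *Under the hypotheses of Theorem 1, one can choose the list, the set $J$ and $0<\kappa\le1/20$ as follows. For $(j,j')\in J$ we have $\lambda(X_j,Y_j)\ge1/2$. For every large prime $p$ there are real kernels $\nu_p,w_p$ on $\mathbb Z/p^m$, bounded by $p^{C}$ and invariant under simultaneous invertible affine maps of the variables, such that:*

- **(L1)** *$\nu_p$ is reflection positive and has mean $1$.*
- **(L2)** *$\|\nu_p-1\|_j+\|\mathcal H_pw_p-1\|_j\ll p^{-\kappa}$ for $(j,j')\in J$.*
- **(L3)** *$\mathcal H_pw_p-\nu_p$ is a finite sum of real kernels $T$, each defined modulo a power $q_T$ of $p$, with $\sum_Tq_T^\kappa\|T\|_*\ll p^{-1-\kappa}$.*

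In case (a), let $X_1$ have $\lambda(X_1,Y_1)\ge3/2$ and append all singletons. Take $J=\{(1,1)\}$ and $\nu_p=w_p=1$. Lemma 3(i) then gives everything. The rest of this section treats (b) and (c).

### 4.1. Preliminaries

Let $E=\sum_{i=1}^mH_{p^i}$. Let $E_b$ be $E$ evaluated on block $b$, and put $E_{\mathcal B}=\prod_{b\in\mathcal B}E_b$.

Let $\mathcal E_j$ be the set of edges $\{v,v+e_j\}$. For a set $\sigma$ of edges, let $\Delta_\sigma$ be the density of the uniform probability measure on configurations modulo $p^m$ that are constant along each edge of $\sigma$. Put $\Phi_l=\Delta_{\mathcal E_l}$. This kernel is reflection positive, and in direction $l$ it is the identity form.

We shall construct $\nu$ and $w$ as sums of $O(1)$ terms, and finally divide both by $\mathbb E\nu$. By the estimate in (L2), this mean is $1+O(p^{-\kappa})$. Each $\nu$ will be invariant under translations of $V$, so the forms $\nu_j$ are symmetric. Boundedness and affine invariance will be evident. For (L3), with $\kappa$ small, it suffices to check two things.

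- **(E1)** $(1+E_0)w-\nu$ is a sum of $O(1)$ terms with $\|T\|_*\ll p^{-1-c}$.
- **(E2)** $\|H_{p^i}T\|_*\ll ip^{-i/4}$ for every term $T$ of $w$ and every $i>m$.

We use three rules.

**(R1) Pinning.** In $\Delta_\sigma E_{\mathcal B}$, condition on ("pin") all vertices on edges of $\sigma$ and all vertices shared by two blocks. A tensor product remains. Lemma 3(i) and Cauchy–Schwarz in the pinned variables give
$$\|\Delta_\sigma E_{\mathcal B}\|_j\ll\prod_{b\in\mathcal B}p^{-\lambda(X_j\setminus P_b,\,Y_j\setminus P_b)},$$
provided these values of $\lambda$ are nonnegative. Here $P_b$ is the set of pinned roles of $b$. The measures $\alpha,\beta$ are the two marginals of $\Delta_\sigma$. A factor $H_{p^i}$ in place of $E_0$ contributes $ip^{-i\lambda}$.

**(R2)** Suppose $\sigma$ contains no $j$-edge, and no path in $\sigma$ joins two vertices of block $b$. Then the same bound holds for $\Delta_\sigma E_b$ with $P_b=\emptyset$. To see this, replace $F$ and $G$ by their conditional expectations on the block variables.

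**(R3)** As an operator from the variables $(y,y')$ to $(x,x')$, the kernel $T_1(x;y)T_2(x,x';y')$ has $L^2$ norm at most $\|T_1\|\sup_x\|T_2(x,\cdot\,;\cdot)\|$. To see this, apply $T_1$ first.

In directions where these rules give nothing, we use $\|T\|_j\le\mathbb E|T|$ and (F4), after pinning if necessary. We call this the *$L^1$ bound*.

### 4.2. Generic forms

List all $4$-subsets of $[s]$, and take $J=\{(j,j):j\le k\}$. The $v_i$ have pairwise Hamming distance at least $2$, and no four sum to zero. Genericity and $s\ge8$ give
$$\lambda(X_j,Y_j)\ge1,\qquad\lambda(X_j\setminus P,Y_j\setminus P)\ge\tfrac12\quad(|P|\le2).$$
Set
$$\nu=1+\sum_bE_b+Cp^{-1}\sum_l\Phi_l,\qquad w=\nu-E_0.$$
In each direction $\sum_b E_b$ has $L^2$ norm $O(p^{-1})$. So $\nu$ is reflection positive when $C$ is large.

The terms of $(1+E_0)w-\nu$ are $E_0E_b$ with $b\ne0$, and $Cp^{-1}\Phi_lE_0$. Each has norm $O(p^{-1})$ in every direction, by (R1) or the $L^1$ bound. Each also has norm $O(p^{-3/2})$ in some direction:

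- for $Cp^{-1}\Phi_lE_0$, use (R2) with $j\ne l$;
- for disjoint blocks, use (R1);
- for blocks sharing $v_i$ and $v_{i'}$, choose $X_j\supset\{i,i'\}$ and use (R3).

This proves (E1). The rules (R1), (R2) and the $L^1$ bound give (E2) and (L2) directly.

### 4.3. The cases within (c)

By (a) we may assume $r\le2$. Join distinct indices $i,i'$ when $Q_{ii'}\neq0$. This graph has no isolated vertex, since $\ker Q$ is spanned by $\mathbf 1$.

Suppose $r=2$, with a nonsingular minor in rows $1,2$ and columns $3,4$. Every $i\ge5$ is adjacent to one of $1,\dots,4$. Otherwise $i$ has a neighbour $i'\ge5$, and rows $1,2,i$ with columns $3,4,i'$ form a nonsingular minor. After relabelling, $z=3$ therefore has at least $18$ neighbours outside $\{1,2,3,4\}$.

Suppose $r=1$. By [K2, Lemma 5.1], $Q$ differs from a diagonal matrix either by a matrix supported on one row and the corresponding column, or by a symmetric matrix of rank one. So the graph is a star or is complete. For a star with centre $z$, translation invariance gives $Q=\sum_{i\neq z}d_i(x_i-x_z)^2$ with all $d_i\ne0$.

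### 4.4. Off-rank two, and stars

If $r=2$, let $S=S'$ be a set of $50$ indices that contains $1,2$ and $18$ neighbours of $z$, but neither $3$ nor $4$. For a star, let $S,S'$ be sets of $50$ leaves with $|S\cap S'|=25$.

List $S$ ten times, then $S'$ ten times, then each $S\triangle\{i\}$ with $i\ne z$ twice. Take $J=\{(j,j+10):j\le10\}$. Then $v_z=0$, the other $v_i$ are linearly independent, and all pairwise distances are at least $2$. For every $j$, the index $z$ lies in $Y_j$ and has at least $17$ neighbours in $X_j$. Set
$$\nu=\sum_{|\mathcal B|\le8}E_{\mathcal B}+Cp^{-1/2}\sum_l\Phi_l,$$
and obtain $w$ by deleting the terms with $0\in\mathcal B$.

*Claim.* In every direction $j$, with uniform measures, $E_{\mathcal B}$ has norm $O(p^{-1/2})$ if $1\le|\mathcal B|\le9$, and $O(p^{-3/2})$ if $|\mathcal B|=9$.

Call the vertex $b$ the centre of block $b$. For the first bound, select any one block. For the second, take a linear functional $\xi$ on $V$ with $\xi(v_i)=1$ for all $i\ne z$, and select three blocks with the same value of $(b(j),\xi(b))$. Their centres lie in the same half, and none lies in another selected block.

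Pin all shared vertices except the selected centres. At most $16$ roles of any block are shared. So the selected blocks now have disjoint variables, and each has $\lambda\ge1/2$. Every other block has $\lambda\ge0$, even with the selected centres fixed. Adding these blocks one at a time by (R3) proves the claim.

The claim shows that $\nu$ is reflection positive for large $C$. Selecting block $0$ in the same argument gives $\|H_{p^i}E_{\mathcal B}\|_j\ll ip^{-i/2}$ for $0\notin\mathcal B$, $|\mathcal B|\le8$. Together with (R2) and the $L^1$ bound, this gives (E2) and (L2).

The terms of $(1+E_0)w-\nu$ are products of nine blocks, which the claim handles, and the terms $Cp^{-1/2}\Phi_lE_0$. We shall show that
$$\|\Phi_lE_0\|_{j,j'}\ll p^{-3/4}\qquad\text{for }(j,j')\in J\text{ with }l\notin\{j,j'\}. \tag{3}$$
At most one pair in $J$ is excluded, and there we use the $L^1$ bound. Since $\frac12+\frac9{10}\cdot\frac34>1$, (E1) follows.

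If $r=2$, then $\lambda(X_j,Y_j)=1$, and (3) follows from (R2). For a star, (R2) handles $H_{p^i}$ with $i\ge2$, so only $H_p$ remains. Passing to the cube $V/\langle e_l\rangle$, we may ignore $\Phi_l$.

Write $Q=Q_1(t,x)+Q_2(t,y)$. Here $t$ is the central variable, $y$ consists of the leaves in $S$, and $x$ of the other leaves. Then
$$(H_p)_j(F,G)=\mathbb E_t\sum_{a=1}^{p-1}\widehat F(a,t)\widehat G(a,t),$$
where $\widehat F=\mathbb E_xF(t,x)e(aQ_1/p)$ and $\widehat G=\mathbb E_yG(y)e(aQ_2/p)$. Apply Cauchy–Schwarz.

The proof of Lemma 3(i) gives $\mathbb E_t\sum_a|\widehat G|^2\ll p^{-1}\|G\|_2^2$. So we may take $B'$ diagonal, with $\mathbb E|B'|\ll p^{-1}$. The form $\mathbb E_t\sum_a|\widehat F|^2$ has kernel
$$B=p\,1_{t\equiv t'\ (p)}\;c_p\big(Q_1(t,x)-Q_1(t,x')\big).$$
In direction $j'$, the variables $t,t'$ lie in the same half. The form $Q_1(t,x)-Q_1(t,x')$ has cross rank $1$ and at least $50$ leaves on each side, so it has $\lambda=1/2$. Lemma 3(i), applied as in (R2), gives $\|B\|_{j'}\ll p^{-1/2}$. This proves (3).

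### 4.5. Off-rank one with complete graph

Let $X_1,\dots,X_s$ be the translates modulo $s$ of the Golomb ruler
$$\{0,1,6,10,23,26,34,41,53,55\},$$
and take $J=\{(j,j):j\le s\}$. Since $s\ge111$, two translates share at most one point. Each index lies in ten translates. So any nonempty set of at most four indices is met in exactly one point by at least seven translates. Hence the $v_i$ have pairwise distance at least $7$, and no four sum to zero. By Lemma 4,
$$\lambda(X_j\setminus P,Y_j\setminus P)=\tfrac12\qquad\text{if }|P|\le20\text{ and }|X_j\setminus P|\ge4. \tag{4}$$
If $|P|\le12$, the last condition fails for at most one $j$, since $7+7-1>12$.

Put $\omega=p^{-0.51}$ and $a_\sigma=\omega\,p^{0.03(11-|\sigma|)}$, so that $a_\sigma\le p^{-0.18}$. Define
$$\mathcal D=\sum_j\sum_{\sigma\subset\mathcal E_j}a_\sigma\Delta_\sigma+\omega\sum_{j\ne l}\ \sum_{\substack{\sigma\subset\mathcal E_j\\ \sigma+e_l=\sigma}}\Delta_{\mathcal E_l\cup\sigma}.$$
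Each inner sum is reflection positive. In a direction occurring in its indexing, every summand is positive semidefinite. In any other direction, the sum is a function of one half times the same function of the other half.

It follows that $\mathcal D_l(F,F)$ is at least each of
$$a_\sigma\|\mathbb E(F\mid x_\sigma)\|_2^2\quad(\sigma\subset\mathcal E_l),\qquad\qquad\omega\|F\|^2_{L^2(\Delta_{\sigma'})}. \tag{5}$$
Here $\sigma'$ is any set of parallel edges in the half-cube, possibly empty.

Let $\sigma\subset\mathcal E_j$ with $|\sigma|\le10$, and let $P$ be the set of roles of block $b$ lying on edges of $\sigma$. Call $(\sigma,b)$ *exceptional* if $|X_j\setminus P|\le3$. In that case $|\sigma|\ge7$ and $|P\setminus X_j|\le3$.

For an exceptional pair, let $\sigma^+$ be $\sigma$ together with the $j$-edges through the roles $X_j$ of $b$. Write $x$ for the half containing these roles and $y$ for the other half. Put
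$$(\Gamma G)(x_{\sigma^+})=\mathbb E_y\big[G(y)E_b(x,y)\mid y_\sigma=x_\sigma\big].$$
Define the kernel $T_{\sigma,b}$ by $(T_{\sigma,b})_j(F,G)=\langle\Gamma F,\Gamma G\rangle$. It is positive semidefinite in direction $j$, and
$$|(\Delta_\sigma E_b)_j(F,F)|\le\|\mathbb E(F\mid x_{\sigma^+})\|_2\;(T_{\sigma,b})_j(F,F)^{1/2}. \tag{6}$$

Explicitly, $T_{\sigma,b}$ is $\Delta_\sigma$ times an average of products of two copies of $E$. The roles in $X_j\setminus P$ take common values, over which we average. The other roles sit in blocks $b$ and $b+e_j$. Pinning $\sigma$ and these common values leaves two copies in disjoint variables. For $l\ne j$ we have $|X_l\setminus(X_j\cup P)|\ge6$. So (4) and (F4) give
$$\|T_{\sigma,b}\|_l\ll p^{-1}\quad(l\ne j),\qquad\mathbb E|T_{\sigma,b}|\ll1. \tag{7}$$
The measures in the first bound are the marginals of $\Delta_\sigma$.

Now set
$$\nu=\sum_{|\mathcal B|\le2}E_{\mathcal B}+\mathcal D+\sum_j\sum_{\substack{\sigma\subset\mathcal E_j\\|\sigma|\le10}}\sum_ba_\sigma\Delta_\sigma E_b+p^{-1/4}\sum_{(\sigma,b)\text{ exceptional}}T_{\sigma,b}.$$

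*Reflection positivity.* Fix a direction $l$. The terms $1$, $\mathcal D$ and $p^{-1/4}T_{\sigma,b}$ with $\sigma\subset\mathcal E_l$ are positive semidefinite. We show that every other term, evaluated at $(F,F)$, is $o(1)$ times their sum as $p\to\infty$.

1. For $E_b$, let $\sigma$ be the ten $l$-edges through the roles $X_l$. The term is $\ll p^{-1/2}\|\mathbb E(F\mid x_\sigma)\|_2\|F\|_2$. Use (5) and $a_\sigma\omega=p^{-0.99}$.
2. Products $E_bE_{b'}$, and the terms $p^{-1/4}T_{\sigma,b}$ with $\sigma\not\subset\mathcal E_l$, have norm $O(p^{-1})=o(\omega)$ by (R1) and (7). The measures involved are among those in (5).
3. Consider $a_\sigma\Delta_\sigma E_b$, where either $\sigma\not\subset\mathcal E_l$ or $(\sigma,b)$ is not exceptional. By (R2) or (R1) respectively, its norm is $O(p^{-0.68})=o(\omega)$, again with measures from (5).
4. For exceptional $(\sigma,b)$ with $\sigma\subset\mathcal E_l$, use (5), (6) and $a_\sigma^2/a_{\sigma^+}\le p^{-0.39+0.09}=o(p^{-1/4})$.

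There are $O(1)$ terms, so $\nu$ is reflection positive for large $p$.

*The error.* Obtain $w$ from $\nu$ by deleting all the $T_{\sigma,b}$ and all terms with a factor $E_0$. The table lists the terms of $(1+E_0)w-\nu$, up to sign, with an exponent $\theta$ such that $\|T\|_*\ll p^{-\theta}$. In the excepted directions we use the $L^1$ bound.

| Term | Estimate used | $\theta$ |
|---|---|---|
| $E_0E_bE_{b'}$ | (R1) and (4), in all directions | $3/2$ |
| $a_\sigma\Delta_\sigma E_0$ with $\lvert\sigma\rvert\ge11$, and $\omega\Delta_{\mathcal E_l\cup\sigma}E_0$ | (R2), except in at most two directions | $1.01-1/s$ |
| $a_\sigma\Delta_\sigma E_0E_b$ with $\lvert\sigma\rvert\le10$ | (R1) and (4), except in at most two directions | $1.18-2/s$ |
| $p^{-1/4}T_{\sigma,b}$ | (7), except in one direction | $1.25-1/s$ |

All these exponents exceed $1$, which proves (E1).

For each term $T$ of $w$, the same rules give $\|H_{p^i}T\|_j\ll ip^{-i/2}$ in all but at most two directions, and $O(1)$ in those. This proves (E2). For (L2), use (R1) on the products of blocks. Every other term has coefficient at most $p^{-0.18}$, and the $L^1$ bound suffices.

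This completes the proof of Proposition 6. ∎

## 5. Fourier lifts

For a trigonometric polynomial $g$ on $\widehat{\mathbb Z}=\prod_p\mathbb Z_p$, let $g_q$ be the part whose frequencies have exact denominator $q$. Call a real $g$ *$M$-tame* if $g=\sum_{q\le M}g_q$ and
$$\sum_q\mathbb E\big(g_q^2\mid(x_p)_{p\mid u}\big)\ll_\varepsilon(Mu)^\varepsilon$$
for every $u\ge1$ and all values of the conditioned coordinates. Estimates for tame functions depend on these implied constants, which will always be uniform. We use Rankin's bound $\#\{q\le M:q\mid u^\infty\}\ll(Mu)^\varepsilon$.

**Lemma 7.** *(i) Let $\mathcal I$ be an interval of at least $D^3$ integers, where $D\le M$, and let $f:\mathcal I\to[-1,1]$. Then $g(x)=\sum_{q\le D}\mathbb E_{y\in\mathcal I}f(y)c_q(x-y)$ is $M$-tame.*

*(ii) If $g$ is $M$-tame, then its average over a residue class modulo $h$, as a function of the coordinates $p\nmid h$, is $Mh$-tame.*

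*Proof.* (i) Write $q=q_1q_2$ with $q_1\mid u^\infty$ and $(q_2,u)=1$. The conditional mean of $g_q^2$ is
$$\sum_{\substack{a\bmod q_2\\(a,q_2)=1}}\big|\mathbb E_yf(y)\,c_{q_1}(x-y)\,e(ay/q_2)\big|^2.$$
Expand $c_{q_1}(n)=\sum_{h\mid q_1}\mu(q_1/h)\,h1_{h\mid n}$. For each $h$, the variable $y$ runs over a progression with $\gg D^2$ terms and difference coprime to $q_2$. The large sieve bounds the corresponding sum over $a$ and $q_2$ by $O(1)$. The total is $\ll\sum_{q_1}\tau(q_1)^2\ll(Mu)^\varepsilon$.

(ii) The $q$-part of the new function is an average of $\sum_{q_1\mid h^\infty}g_{q_1q}$. Use Cauchy–Schwarz, Rankin's bound, and tameness with $uh$ in place of $u$. ∎

A kernel modulo a power of $p$ is *invariant* if it is unchanged by simultaneous translation of all variables. Its one-vertex marginals are then constant.

**Lemma 8.** *Let $T_p$ be invariant complex kernels, for finitely many primes $p$, with $|\mathbb ET_p|\le1$ and $\|T_p\|_j\ll1$. If the $g_v$ are $M$-tame, then $(\bigotimes_pT_p)(g_v)\ll M^\varepsilon$.*

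*Proof.* Put $T_p=1$ at all other primes.

*Step 1: the case $\mathbb E|T_p|\ll1$.* For squarefree $n$, let $g^{(n)}$ be the sum of those $g_q$ for which $q$ has radical $n$. Put $\mathcal S(g)^2=\sum_n(g^{(n)})^2$, so that $\mathcal S(g)^2\ll M^\varepsilon\sum_q g_q^2$.

Expand all but one factor of $(\sum_q g_q^2)^l$, and apply tameness to the last factor. By induction on $l$, the mean is $O(M^\varepsilon)$ for each fixed $l$. Hence $\mathbb E\,\mathcal S(g)^d\ll M^\varepsilon$.

Now expand the form over tuples $(n_v)$. A term vanishes if some prime divides exactly one $n_v$. Let $\pi_p$ be the probability density proportional to $1+|T_p|$, and let $\pi=\bigotimes\pi_p$. Primes dividing no $n_v$ contribute factors of modulus at most $1$. So every other term is $\ll M^\varepsilon\int\prod_v|g_v^{(n_v)}|\,d\pi$.

For these terms write $n_v=\prod_{U\ni v}m_U$, where $U$ runs over subsets of $V$ with $|U|\ge2$. Sum over one $m_U$ at a time, using
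$$\sum_m\prod_{v\in U}b_v(m)\le\prod_{v\in U}\Big(\sum_m b_v(m)^2\Big)^{1/2}.$$
Each $n_v$ has $O(M^\varepsilon)$ such factorisations. So the sum of the integrands is pointwise $\ll M^\varepsilon\prod_v\mathcal S(g_v)$. Since $\pi$ has uniform marginals, Hölder's inequality finishes this case.

*Step 2: the general case.* By adding constants, write each $T_p$ as the average of two kernels whose means have modulus $1$. We may thus assume $\mathbb ET_p=1$. Averaging over translations, we may also take the measures $\alpha,\beta$ in the bound for $T=T_p$ to be invariant.

The form $T_j(F,G)-T_j(F,1)T_j(1,G)$ is bounded on $L^2(\alpha)\times L^2(\beta)$. It is unchanged when constants are added to $F$ or $G$. Hence, for some $C'\ll1$,
$$|T_j(F,G)|^2\le\big(|T_j(F,1)|^2+C'\operatorname{Var}_\alpha F\big)\big(|T_j(1,G)|^2+C'\operatorname{Var}_\beta G\big).$$
The two Hermitian forms on the right have invariant kernels of mean $1$ and bounded $L^1$ norm. Tensorise this inequality and apply Step 1 to both factors. ∎

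Fix a smooth $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

**Lemma 9.** *Let $T_{p,i}$ be finitely many invariant kernels, and let the $g_v$ be $M$-tame. For $n=\prod p^{i_p}$ put $b_n=(\bigotimes_pT_{p,i_p})(g_v)$. Fix $\gamma>0$. Suppose that for $\operatorname{Re}\zeta=\gamma$ the kernel $\sum_ip^{i\zeta}T_{p,i}$ has mean of modulus at most $\Lambda_p$ and norm $\|\cdot\|_j\ll\Lambda_p$. Then*
$$\sum_n(1-\psi(n/K))\,b_n\ll M^\varepsilon K^{-\gamma}\prod_p\Lambda_p.$$

*Proof.* The function $(1-\psi(e^x))e^{-\gamma x}$ is Schwartz. So $1-\psi(n/K)$ is an integral of $(n/K)^\zeta$ over $\operatorname{Re}\zeta=\gamma$ against a fixed integrable weight. Apply Lemma 8 to the Euler product $\sum_n n^\zeta b_n$. ∎

Let $p_0$ be large, and put $\nu_p=w_p=1$ for $p\le p_0$. From now on $\nu=\bigotimes_p\nu_p$ and $\|g\|=\|g\|_\nu$. Only the finitely many primes on which $g$ depends matter here.

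This seminorm is invariant under invertible affine maps in each coordinate. So averaging over coordinates does not increase it. By (2), $\|g\|\ge|\mathbb Eg|$. For $M$-tame $g$ we have
$$\|g\|\ll M^\varepsilon,\qquad\text{and}\qquad\|g\|\ll M^\varepsilon D^{-c}\ \text{ if }g_q=0\text{ for all }q\le D. \tag{8}$$
The first bound is Lemma 8. For the second, apply Lemma 9 and (L2) with $T_{p,0}=1$ and $T_{p,1}=\nu_p-1$, noting that $b_n=0$ when $n^m\le D$.

## 6. Proof of Theorem 1

We choose $p_0$ large, then an integer $i_0$ large, then $\eta>0$ small, all in terms of $Q$. Implied constants in error terms may depend on these choices, but the exponents $c,C$ do not.

Suppose that $N$ is large, that $|A|\ge N^{1-\eta/2}$, and that $A$ contains no zero with distinct coordinates. We derive a contradiction.

### Step 1: an extremal progression

For a progression $\Pi=\{a+hy:y\in[n]\}\subset[N]$, put
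$$g_\Pi(x)=\sum_{q\le n^{1/4}}\mathbb E_{y\in[n]}1_A(a+hy)\,c_q(x-y).$$
Choose $\Pi$ to maximise $|\Pi|^\eta\|g_\Pi\|$. Write $M=|\Pi|$, $\Theta=\|g_\Pi\|$ and $f(y)=1_A(a+hy)$.

Comparison with $[N]$ gives $M^\eta\Theta\ge N^{\eta/2}$, while (8) gives $\Theta\ll M^\eta$. Hence
$$M\gg N^{1/4},\qquad\Theta\ge M^{-\eta/2}. \tag{9}$$
The support of $f$ also contains no zero with distinct coordinates.

Take $2^\ell\asymp M^{1/10}$. For $t\in(0,1]$, let $\mathcal I(t)$ be the dyadic interval of length $2^{-\ell}$ containing $t$, and put
$$g(t,x)=\frac{2^\ell}M\sum_{y/M\in\mathcal I(t)}f(y)\sum_{q\le M^{1/4}}c_q(x-y).$$
Each $g(t,\cdot)$ is $M$-tame, and the average over $t$ is $g_\Pi$.

A *cell* $Z$ consists of a dyadic interval of length $2^{-i}$, with $i\le\ell$, and a residue class to some modulus $h$. Its *index* is $D=2^ih$. Let $g_Z$ be the average of $g$ over $Z$, as a function of the coordinates $p\nmid h$. We claim that
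$$\|g_Z\|\ll(MD)^\varepsilon\ \text{ always},\qquad\|g_Z\|\le(1+o(1))D^\eta\Theta\ \text{ if }D\le M^{1/20}. \tag{10}$$

The first bound follows from Lemma 7 and (8). For the second, the integers $y$ with $(y/M,y)\in Z$ form a progression $\{y_0+hy':y'\in[n]\}$ with $n=M/D+O(1)$. Let $\Pi'\subset\Pi$ be the corresponding subprogression. Obtain $g'$ from $g_{\Pi'}$ by averaging over the coordinates $p\mid h$ and substituting $(x-y_0)/h$ for $x$. By extremality,
$$\|g'\|\le\|g_{\Pi'}\|\le(M/n)^\eta\Theta.$$

For $q\le M^{1/5}$ coprime to $h$, both $g_Z$ and $(nD/M)g'$ have $q$-part
$$\frac DM\sum_{(y/M,\,y)\in Z}f(y)c_q(x-y).$$
Their difference is $Mh$-tame, so by (8) it has norm $O(M^{-c})$. By (9), this is $o(\Theta)$ when $\eta$ is small. This proves (10).

### Step 2: the weighted count is small

Let $R=M^{1/100}$ and
$$\Psi(t)=\int_{\mathbb R}\psi(|\beta|/R)\,e(\beta Q(t))\,d\beta.$$
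By (F2), $\mathbb E|\Psi|\ll1$, and $\mathbb E\Psi$ tends to a positive limit as $M\to\infty$. Let $\Psi_i$ be the average of $\Psi$ over dyadic cubes of side $2^{-i}$. Take $I$ with $2^I\ge M$, and set
$$\Sigma=\Big(\Psi_\ell\otimes\bigotimes_{p\le M}\mathcal H_pw_p\Big)(g).$$
We shall show that
$$\Sigma\ll M^{-c}. \tag{11}$$

Let $K$ be a small fixed power of $M$. For squarefree $q\le2K$, put $w'_q=\bigotimes_{p\mid q}(w_p-1)$. This is a combination of products of indicators of residue classes, with total coefficient size $O(K^C)$. By (F3),
$$M^2\,\mathbb E_{y\in[M]^V}\,w'_q(y)\,1_{Q(y_{v_1},\dots,y_{v_s})=0}\prod_vf(y_v)\ll K^CM^{-1+\varepsilon}.$$

Write the indicator as $\int_0^1e(\alpha Q)\,d\alpha$, and insert the major arc weight
$$\sum_n\psi(n/R)\sum_{\substack{a\bmod n\\(a,n)=1}}\psi\big(M^2\|\alpha-a/n\|/R\big).$$
This weight lies in $[0,1]$ and equals $1$ outside $\mathfrak m$. By Lemma 3(iii), the error is $O(K^CM^\varepsilon R^{-1/2})$. The effect is to replace $M^21_{Q=0}$ by $\sum_n\psi(n/R)H_n(y)\Psi(y/M)$.

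Replacing $\Psi$ by $\Psi_\ell$ costs $O(K^CR^42^{-\ell})$. The remaining arithmetic kernels have period $nq^m\le M^{1/4}$, so $f$ may be replaced exactly by $g$. Thus
$$\sum_n\psi(n/R)\,(\Psi_\ell\otimes H_nw'_q)(g)\ll K^CM^{-c}.$$

We now use Lemma 9 twice, in a direction $j$ with $(j,j')\in J$. Each time we fix the real variables and afterwards integrate against $|\Psi_\ell|$.

First take $\gamma=1/4$ and $T_{p,i}=H_{p^i}$, multiplied by $w_p-1$ when $p\mid q$. By Lemma 3(i) and (F1), we may take $\Lambda_p=1+O(p^{-5/4})$ for $p\nmid q$. For $p\mid q$ we may take $\Lambda_p=p^C$, since multiplying by a product of one-variable indicators does not increase $\|\cdot\|_j$. This removes the cutoff in $n$ and gives
$$\Big(\Psi_\ell\otimes w'_q\bigotimes_{p\le M}\mathcal H_p\Big)(g)\ll K^CM^{-c}.$$

Sum this over $q$ with weight $\psi(q/K)$. Then take $T_{p,0}=\mathcal H_p$, $T_{p,1}=\mathcal H_p(w_p-1)$ and $\gamma=\kappa/2$. By (L2) and Lemma 3(i), $\|T_{p,1}\|_j\ll p^{-\kappa}$. By (L1), (L3) and (F1), $\mathbb ET_{p,1}\ll p^{-1-\kappa}$. So we may take $\Lambda_p=1+O(p^{-1-\kappa/2})$. Removing the cutoff in $q$ gives
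$$\Sigma\ll K^{C+1}M^{-c}+M^\varepsilon K^{-\kappa/2}.$$
This proves (11), if $K$ is a small enough power of $M$.

### Step 3: the weighted count is large

Put $W=\prod_{p\le p_0}p^{i_0}$, and decompose
$$\Psi_\ell=\Psi_{i_0}+\sum_{i_0<i\le\ell}(\Psi_i-\Psi_{i-1}),\qquad\bigotimes_{p\le p_0}\mathcal H_p=W1_{W\mid Q}+\sum_{n\nmid W}H_n.$$
Here $n$ runs over divisors of $\prod_{p\le p_0}p^I$. Lemma 3(i) gives $\|H_n\|_*\ll\tau(n)n^{-1/2}$.

We also have $\|\Psi_i-\Psi_{i-1}\|_*\ll2^{-i/10}$. Indeed, the part of $\Psi$ with $|\beta|\le2^{i/4}$ has gradient $O(2^{i/2})$, so it contributes $O(2^{-i/2})$. The rest has $L^2$ operator norm $O(i2^{-i/8})$ by Lemma 3(ii), and dyadic averaging does not increase that norm.

Let $U_0=\Psi_{i_0}\otimes W1_{W\mid Q}$. By (F1) and (F2), there are $c_0,C_0>0$ depending only on $Q$ such that
$$\mathbb EU_0\ge4c_0,\qquad\mathbb E|U_0|\le C_0,$$
once $i_0$ is large in terms of $p_0$ and $M$ is large.

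For $p_0<p\le M$, write $\mathcal H_pw_p=\nu_p+\sum T$ as in (L3). Multiply out all these decompositions. Every term has the form $U\otimes\nu'$. Here $U$ is a kernel on the cells of some index $D(U)$, and $\nu'$ is the product of the $\nu_p$ at the remaining primes. The main term has $U=U_0$.

Submultiplicativity gives, uniformly in $M$,
$$\sum_UD(U)^\kappa\|U\|_*\ll_{p_0,i_0}1 \tag{12}$$
and
$$\sum_{U\ne U_0}\|U\|_*\le C_0\Big(\prod_{p>p_0}(1+Cp^{-1-\kappa})-1\Big)+O_{p_0}(2^{-i_0/10}).$$
Choose $p_0$, and then $i_0$, to make the right side at most $c_0/2$. By (12), we can then take $\eta$ so small that
$$\sum_{U\neq U_0}D(U)^{\eta d}\|U\|_*\le c_0.$$

Apply Lemma 5 and (10) to each term with $U\ne U_0$. Those with $D(U)\le M^{1/20}$ contribute at most $(c_0+o(1))\Theta^d$ in total. By (12), the others contribute $O(M^{-c})$.

The main term is
$$\mathbb E_{(Z_v)}\,U_0\big((Z_v)\big)\,\nu(g_{Z_v}),$$
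where each $Z_v$ runs independently over the cells of length $2^{-i_0}$ and modulus $W$. These have index $D_0=2^{i_0}W$.

By multilinearity, the numbers $\nu(g_{Z_v})$ have mean $\Theta^d$. By (2) and (10), each is at most $(1+o(1))D_0^{\eta d}\Theta^d$. Therefore
$$\mathbb E\,\big|\nu(g_{Z_v})-\Theta^d\big|\le2\big(D_0^{\eta d}-1+o(1)\big)\Theta^d.$$
Also $|U_0|\le C_0D_0^s$. So the main term is at least $3c_0\Theta^d$ when $\eta$ is small.

Altogether $\Sigma\ge c_0\Theta^d-O(M^{-c})$. With (9) and (11), this gives $M^{-\eta d/2}\ll M^{-c}$, which is false for small $\eta$ and large $N$. Hence $|A|<N^{1-\eta/2}$ for all large $N$, and Theorem 1 follows. ∎

## References

- [B] F. A. Behrend, *On sets of integers which contain no three terms in arithmetical progression*, Proc. Nat. Acad. Sci. USA 32 (1946).
- [D] H. Davenport, *Analytic methods for Diophantine equations and Diophantine inequalities*, 2nd ed., Cambridge University Press, 2005.
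- [FILS] J. Fröhlich, R. Israel, E. Lieb and B. Simon, *Phase transitions and reflection positivity I*, Comm. Math. Phys. 62 (1978).
- [K1] E. Keil, *Translation invariant quadratic forms in dense sets*, arXiv:1308.6680.
- [K2] E. Keil, *Some refinements for translation invariant quadratic forms in dense sets*, arXiv:1408.1535.
- [L] J. Liu, *Integral points on quadrics with prime coordinates*, Monatsh. Math. 164 (2011).
- [LMP] A. Lott, Á. Magyar and N. R. Ponagandla, *Power-saving density bounds for $K$-point configurations in $\mathbb Z^d$*, arXiv:2609.13126.
- [LSS] J. Leng, A. Sah and M. Sawhney, *Improved bounds for Szemerédi's theorem*, arXiv:2402.17995.
- [O1] OpenAI, *A power saving for square-difference-free sets*, preprint, 2026.
- [O2] OpenAI, *Quasipolynomial bounds for arithmetic progressions*, preprint, 2026.
- [PTZZ] Z. Pei, M. Tan, W. Zhang and L. Zhao, *Translation invariant quadratic forms in 8 variables and dense sets of primes*, arXiv:2610.01091.
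- [Z1] L. Zhao, *The quadratic form in 9 prime variables*, arXiv:1402.3697.
- [Z2] L. Zhao, *On translation invariant quadratic forms in dense sets*, Int. Math. Res. Not. (2019).
- [Z3] L. Zhao, *Translation invariant quadratic forms and dense sets of primes*, Trans. Amer. Math. Soc. 375 (2022), 725–752.
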